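\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\cH{\mathcal{H}}
\newcommand\cE{\mathcal{E}}
\newcommand\eps{\varepsilon}
\newcommand\Ric{\operatorname{Ric}}

\begin{document}

\title[Morrey bounds on Ricci curvature]
{Volume comparison and Poincar\'e inequalities under critical
Morrey bounds on the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete Riemannian manifolds of dimension $n\geq3$ on which the
negative part of the Ricci curvature is small in the scale invariant Morrey
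class with exponent $p$. For $p>(n-1)/2$ we prove almost sharp Bishop and
Bishop--Gromov inequalities and the $L_1$ Poincar\'e inequality. Gaussian heat
kernel bounds and Gromov--Hausdorff precompactness follow. No lower volume
bound, Sobolev inequality, or Kato condition is assumed. For $p\leq(n-1)/2$
there is no uniform doubling or Poincar\'e inequality.
\end{abstract}

\maketitle

\section{Introduction}

This article continues the study, begun by Gallot \cite{Ga} and Yang \cite{Ya},
of manifolds whose Ricci curvature is bounded from below only in an integral
sense. The basic results of the subject are the volume comparison theorem of
Petersen and Wei \cite{PW} and the local isoperimetric inequality of Dai, Wei,
and Zhang \cite{DWZ}. They require the negative part of the curvature to be
small in $L_p$ with $p$ larger than half the dimension. We reach this critical
exponent, go below it, and determine exactly how far one can go.

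Let $(M,g)$ be a complete connected Riemannian manifold without boundary, of
dimension $n\geq3$, with distance $d$ and volume $\mu$. Let $\rho(x)$ be the
least nonnegative number such that $\Ric\geq-\rho(x)g$ at $x$. We impose the
condition
\begin{equation}\label{morrey}
\Big(\fint_{B_r(x)}\rho^p\,d\mu\Big)^{1/p}\leq\theta r^{-2},
\qquad x\in M,\quad 0<r\leq R_0,
\end{equation}
with small $\theta$. If $p>n/2$, it is enough to require it for $r=R_0$. By
\cite{PW} it then passes to smaller radii with a gain of $(r/R_0)^{2-n/p}$.
If $p\leq n/2$, smallness at one scale is not enough (see the examples in
\cite{Ga}). The question is whether smallness at every scale, with no decay as
$r\to0$, still controls the geometry of $M$. We show that it does if and only
if $p>(n-1)/2$. To the best of our knowledge the question was open even for
$p=n/2$.

A model case is the cone $ds^2+(1+\alpha)^2s^2d\omega^2$ over the round sphere,
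smoothed near its vertex, with small $\alpha>0$. Here $\rho$ is of order
$\alpha s^{-2}$ at infinity, and \eqref{morrey} holds with $R_0=\infty$, any
$p<n/2$, and $\theta$ of order $\alpha$. This manifold carries nonconstant
harmonic functions of sublinear growth. Thus the gradient estimates of
Cheng--Yau and Li--Yau are not available in our class.

The other known way to weaken the $L_p$ assumption is to require that $\rho$
have a small Kato constant. This was done by Zhang and Zhu \cite{ZZ}, Rose
\cite{Ro}, Carron \cite{Ca19}, and, for general complete manifolds, by Carron,
Mondello, and Tewodrose \cite{CMT}. Roughly speaking, the Kato condition asks
that the numbers $r^2\fint_{B_r(x)}\rho\,d\mu$ have a small \emph{sum} over
dyadic $r$. With $R_0=\infty$ it excludes the above cone. Results at the
critical scaling have involved further hypotheses. Carron \cite{Ca20} bounds
the volume growth when $\rho\in L_{n/2}$ and the Euclidean Sobolev inequality
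holds. Grigor'yan and Saloff-Coste \cite{GS} prove Harnack's inequality when
$\rho$ decays quadratically away from one point, under conditions on volumes
and on the connectedness of annuli.

The work closest to ours in method is \cite{CMT}. From it we take the idea of
removing the negative curvature by the time change $\tilde g=e^{2f}g$,
$\tilde\mu=e^{2f}\mu$, where $f$ comes from a Schr\"odinger equation with
potential proportional to $\rho$. In \cite{CMT} the Kato condition bounds $f$,
so the two metrics are uniformly bi-Lipschitz. Under \eqref{morrey} no bound on
$\sup f$ is available. We prove instead that $e^f-1$ has a small integral along
\emph{every} minimizing geodesic. This is a trace estimate on a curve for a
function with Laplacian in $L_q$, and it needs $2q>n-1$. Curves play a similar
role in the work of Bonk, Heinonen, and Saksman \cite{BHS} and Costea \cite{Co}
on strong $A_\infty$ weights in $\bR^n$. To construct $f$ we use the
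Fefferman--Phong inequality, which itself depends on the doubling and
Poincar\'e inequalities. An induction on scales breaks this circle.

The results are stated in Section \ref{sec main}. In Section \ref{sec aux} we
show what follows from the existence of a suitable $f$, and in Section
\ref{sec corr} we construct $f$. The proofs are completed in Section
\ref{sec proof}. Section \ref{sec ex} shows that the results are sharp.

We write $B_r(x)$ for open balls, $|E|=\mu(E)$, and
$\phi_E=\fint_E\phi\,d\mu=|E|^{-1}\int_E\phi\,d\mu$. The volume of the
Euclidean unit ball is $\omega_n$, and $\cH^{n-1}$ is the surface measure.
Geodesics are parametrized by arc length. The letter $N$ stands for constants
that may change from line to line.

\section{Main results}\label{sec main}

Fix $R_0\in(0,\infty]$. Radii of balls are always finite.

\begin{assumption}[$p,\theta$]\label{ass}
Inequality \eqref{morrey} holds for all $x\in M$ and $0<r\leq R_0$.
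\end{assumption}

\begin{remark}\label{rem}
(i) The assumption becomes weaker as $p$ decreases. In particular, it covers
the manifolds considered in \cite{DWZ}.

(ii) Suppose that, for some $v,\theta_1>0$,
\begin{equation}\label{weak}
|B_r(x)|\geq vr^n,\qquad |\{\rho>t\}|\leq\theta_1vt^{-n/2}
\qquad\text{for all }x\in M,\ r,t>0.
\end{equation}
For $p<n/2$ and any ball $B$, integrating the distribution function gives
$(\fint_B\rho^p\,d\mu)^{1/p}\leq N(n,p)(\theta_1v/|B|)^{2/n}$. Hence the
assumption holds with $R_0=\infty$ and $\theta=N(n,p)\theta_1^{2/n}$.

(iii) Some smallness of $\theta$ is needed below. The connected sum of two
copies of $\bR^n$ satisfies the assumption with $p=n/2$, $R_0=\infty$, and a
finite $\theta$, but has no uniform Poincar\'e inequality.
\end{remark}

\begin{theorem}\label{thm main}
Let $p>(n-1)/2$ and $\delta\in(0,1]$. There is $\theta=\theta(n,p,\delta)>0$
such that, under Assumption \ref{ass} $(p,\theta)$, for all $x\in M$,
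$0<r\leq R\leq R_0$, and $\phi\in C^\infty(M)$,
\begin{gather}
|B_R(x)|\leq2^\delta(R/r)^{n+\delta}|B_r(x)|,\label{BG}\\
|B_r(x)|\leq(1+\delta)\omega_nr^n,\label{bishop}\\
\int_{B_r(x)}|\phi-\phi_{B_r(x)}|\,d\mu
\leq N(n)\,r\int_{B_{11r}(x)}|\nabla\phi|\,d\mu.\label{poincare}
\end{gather}
\end{theorem}

Behind these inequalities is the fact that every ball is close to a ball in a
weighted manifold with almost nonnegative Bakry--\'Emery curvature. For a
metric $\tilde g$, a measure $\tilde\mu=e^{-\psi}\operatorname{vol}_{\tilde g}$,
and $m>n$, this curvature is
$$
\widetilde{\Ric}_m=\widetilde{\Ric}+\tilde\nabla^2\psi
-\frac{d\psi\otimes d\psi}{m-n}.
$$

\begin{theorem}\label{thm approx}
Let $p>(n-1)/2$ and $\eps\in(0,1]$. There is $\theta=\theta(n,p,\eps)>0$ such
that, under Assumption \ref{ass} $(p,\theta)$, the following holds. For any
$o\in M$ and $r\leq R_0$ there is a smooth $f\geq0$ on $B_{10r}(o)$ for which
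$\tilde g=e^{2f}g$, its distance $\tilde d$, and $\tilde\mu=e^{2f}\mu$ satisfy
\begin{gather*}
\widetilde{\Ric}_{n+\eps}\geq-\eps r^{-2}\tilde g,\qquad
(\tilde\mu-\mu)(B_{10r}(o))\leq\eps|B_r(o)|,\\
d\leq\tilde d\leq d+\eps r\quad\text{on }B_{3r}(o)\times B_{3r}(o).
\end{gather*}
\end{theorem}

\begin{corollary}\label{cor}
For $p>(n-1)/2$ there is $\theta=\theta(n,p)>0$ with the following properties.

(i) For fixed $R_0$, the pointed $n$-manifolds satisfying Assumption \ref{ass}
$(p,\theta)$ form a precompact set in the pointed Gromov--Hausdorff topology.

(ii) On any such manifold the parabolic Harnack inequality holds on balls of
radius less than $R_0$ with a constant $N(n)$. For $t<R_0^2$ the heat kernel
satisfies, with $N=N(n)$,
$$
\frac{e^{-Nd(x,y)^2/t}}{N|B_{\sqrt t}(x)|}\leq G(t,x,y)
\leq\frac{Ne^{-d(x,y)^2/(Nt)}}{|B_{\sqrt t}(x)|}.
$$

(iii) If such a manifold is compact and its diameter is at most $R_0$, then its
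first Betti number is at most $n$.
\end{corollary}

\begin{corollary}\label{cor weak}
There is $\theta_1=\theta_1(n)>0$ such that \eqref{weak} implies the estimates
of Corollary \ref{cor} (ii) with $R_0=\infty$. It also implies that
$v^{1/n}|E|^{1-1/n}\leq N(n)\cH^{n-1}(\partial E)$ for all bounded open sets
$E$ with smooth boundary.
\end{corollary}

These four statements are proved in Section \ref{sec proof}. The range of $p$
in them cannot be enlarged, in any dimension.

\begin{theorem}\label{thm sharp}
Let $0<p\leq(n-1)/2$, $\theta>0$, and $K\geq2$. There are a complete metric on
$\bR^n$ satisfying Assumption \ref{ass} $(p,\theta)$ with $R_0=\infty$ and a
point $x$ such that $|B_4(x)|\geq K|B_{1/2}(x)|$. Moreover, $B_4(x)$ contains
at least $K$ points at mutual distances at least $1$, and the best constant in
\eqref{poincare} for $B_4(x)$ is at least $K/N(n)$.
\end{theorem}

The proof is given in Example \ref{ex 1}. Example \ref{ex 2} shows that for
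$p\leq n/2$ the exponent $n+\delta$ in \eqref{BG} cannot be replaced by $n$.

\section{Auxiliary results}\label{sec aux}

Assumption \ref{ass} is not used in this section. Fix $\delta\in(0,1]$ and set
$$
\nu=n+\delta,\qquad D=2^{n+1},\qquad\eta=1/(4D^2).
$$

\begin{definition}\label{def corr}
Let $\eps\in(0,1]$ and $\lambda=(n-2)(n-2+\eps)/\eps$, so that $\lambda\geq2$.
An \emph{$\eps$-corrector} for $B_1(o)$ is a smooth function $f\geq0$ on
$\Omega=B_{10}(o)$ such that
\begin{gather}
\Delta f+\lambda|\nabla f|^2+\rho\leq\eps\quad\text{in }\Omega,\label{c1}\\
\int_\Omega(e^{2f}-1+|\nabla f|)\,d\mu\leq\eps|B_1(o)|,\label{c2}\\
\int_\sigma(e^f-1)\,ds\leq\eps\label{c3}
\end{gather}
for every minimizing geodesic $\sigma$ of $g$ with endpoints in $B_3(o)$.
(Such geodesics lie in $B_6(o)$.) A corrector for $B_r(o)$ means a corrector
for the unit ball about $o$ in the metric $r^{-2}g$.
\end{definition}

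Given an $\eps$-corrector for $B_1(o)$, we equip $\Omega$ with
$\tilde g=e^{2f}g$ and $\tilde\mu=e^{2f}\mu$, and mark the corresponding
objects with a tilde. Then $\tilde\mu=e^{-\psi}\operatorname{vol}_{\tilde g}$
with $\psi=(n-2)f$. Put $m=n+\eps$. The curvature computation below is the rule
for time changes from \cite{St}, also used in \cite{CMT}.

\begin{lemma}\label{lem change}
We have $\widetilde{\Ric}_m\geq-\eps e^{-2f}\tilde g\geq-\eps\tilde g$ and
$\tilde d\geq d$ in $\Omega$. On $B_3(o)\times B_3(o)$ we have
$\tilde d\leq d+\eps$.
\end{lemma}

\begin{proof}
The formulas for a conformal change are
\begin{align*}
\widetilde{\Ric}&=\Ric-(n-2)(\nabla^2f-df\otimes df)
-(\Delta f+(n-2)|\nabla f|^2)g,\\
\tilde\nabla^2f&=\nabla^2f-2\,df\otimes df+|\nabla f|^2g.
\end{align*}
They give $\widetilde{\Ric}_m=\Ric-(\Delta f)g-\lambda\,df\otimes df$, which is
at least $-\eps g$ by \eqref{c1}. The bounds on $\tilde d$ follow from $f\geq0$
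and \eqref{c3}.
\end{proof}

For $y\in B_3(o)$ the ball $\tilde B_6(y)\subset B_9(o)$ is relatively compact
in $\Omega$, so the usual comparison theory applies in it. Let $J(t)$ be the
density of $\tilde\mu$ in $\tilde g$-polar coordinates about $y$, along a
minimizing geodesic. The bound $\widetilde{\Ric}_m\geq-\eps\tilde g$ implies
that $J(t)/\sinh^{m-1}(\sqrt\eps\,t)$ is nonincreasing \cite{Qi}. We need two
standard consequences of this monotonicity. The first is the Bishop--Gromov
inequality
\begin{equation}\label{wBG}
\frac{\tilde\mu(\tilde B_R(o))}{\tilde\mu(\tilde B_1(o))}
\leq\frac{v_\eps(R)}{v_\eps(1)},\quad1\leq R\leq3,\qquad
v_\eps(R)=\int_0^R\sinh^{m-1}(\sqrt\eps\,t)\,dt.
\end{equation}
The second is the Poincar\'e inequality for locally Lipschitz $\phi$,
\begin{equation}\label{wP}
\inf_{c\in\bR}\int_{\tilde B_2(o)}|\phi-c|\,d\tilde\mu
\leq N_0\int_{\tilde B_4(o)}|\tilde\nabla\phi|_{\tilde g}\,d\tilde\mu.
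\end{equation}
It follows from the segment inequality \cite[Theorem 2.11]{CC}, whose proof uses
only the bound $J(t)\leq NJ(t')$ for $t/2\leq t'\leq t\leq4$. Since $m\leq n+1$
and $\eps\leq1$, we can take $N_0=N_0(n)$. We fix this constant.

\begin{definition}
A ball $B_r(x)$ is \emph{regular} if
\begin{equation}\label{r1}
|B_{tr}(x)|\leq2^\delta t^n|B_r(x)|,\qquad1\leq t\leq2,
\end{equation}
and, for all locally Lipschitz $\phi:M\to[0,1]$,
\begin{equation}\label{r2}
\inf_{c\in\bR}\int_{B_r(x)}|\phi-c|\,d\mu
\leq N_0r\int_{B_{4r}(x)}|\nabla\phi|\,d\mu+\eta|B_r(x)|.
\end{equation}
\end{definition}

Regularity is invariant under rescaling of $g$. A regular ball satisfies
$|B_{2r}(x)|\leq2^\nu|B_r(x)|\leq D|B_r(x)|$.

\begin{lemma}\label{lem reg}
There is $\eps_0=\eps_0(n,\delta)\in(0,1]$ such that any ball having an
$\eps_0$-corrector is regular and satisfies \eqref{bishop}.
\end{lemma}

\begin{proof}
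By scaling, let the ball be $B_1(o)$, and let $f$ be an $\eps$-corrector. We
omit the center $o$ from the notation. Lemma \ref{lem change} gives
$\tilde B_t\subset B_t$, and $B_t\subset\tilde B_{t+\eps}$ for $t\leq3$. By
\eqref{wBG} and \eqref{c2}, for $t\in[1,2]$,
$$
|B_t|\leq\tilde\mu(\tilde B_{t+\eps})
\leq\frac{v_\eps(t+\eps)}{v_\eps(1)}(1+\eps)|B_1|.
$$
As $\eps\to0$, the coefficient tends to $t^n$ uniformly in $t$. This proves
\eqref{r1} for small $\eps$.

Let $0\leq\phi\leq1$ and apply \eqref{wP} to $\phi e^{-f}$. We have
\begin{gather*}
|\tilde\nabla(\phi e^{-f})|_{\tilde g}\,d\tilde\mu
=e^f|\nabla(\phi e^{-f})|\,d\mu\leq(|\nabla\phi|+|\nabla f|)\,d\mu,\\
|\phi-\phi e^{-f}|\leq e^{2f}-1.
\end{gather*}
Since $B_1\subset\tilde B_2$ and $\mu\leq\tilde\mu$, \eqref{c2} gives
\eqref{r2} with $(N_0+1)\eps$ in place of $\eta$.

We turn to \eqref{bishop}. There is a point $y$ with
$$
d(o,y)\leq\sqrt\eps,\qquad e^{f(y)}\leq1+\sqrt\eps.
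$$
If $M=B_{\sqrt\eps}$, this follows from \eqref{c2}. Otherwise it follows from
\eqref{c3} for a minimizing geodesic of length $\sqrt\eps$ starting at $o$.

We use the Riccati inequality in the manner of Wylie and Yeroshkin \cite{WY}.
Along a minimizing $\tilde g$-geodesic from $y$ put $j=J^{1/(n-1)}$ and
$b=e^{2\psi/(n-1)}$, so that $1\leq b\leq e^{2f}$. The mean curvature of the
spheres about $y$ is $H=(n-1)j'/j+\psi'$. By Lemma \ref{lem change},
$$
H'+\frac{H^2}{n-1}\leq-\widetilde{\Ric}(\partial_t,\partial_t)
\leq\psi''+\eps e^{-2f}.
$$
Hence $(n-1)j''+2\psi'j'\leq\eps e^{-2f}j$, and so $(bj')'\leq\eps j$. Also
$j(0)=0$ and $(bj')(0)=e^{\psi(y)/(n-1)}\leq1+\sqrt\eps$. As $b\geq1$, we get
$$
j'(t)\leq1+\sqrt\eps+\eps\int_0^tj\,ds,\qquad\text{whence}\qquad
j(t)\leq(1+\sqrt\eps)\frac{\sinh(\sqrt\eps\,t)}{\sqrt\eps}.
$$
Finally, $B_1\subset\tilde B_{1+2\sqrt\eps}(y)$. Therefore
$$
|B_1|\leq n\omega_n\int_0^{1+2\sqrt\eps}
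\Big((1+\sqrt\eps)\frac{\sinh(\sqrt\eps\,t)}{\sqrt\eps}\Big)^{n-1}dt,
$$
and the right-hand side tends to $\omega_n$ as $\eps\to0$.
\end{proof}

When \eqref{r2} holds at all small scales, the classical boxing argument
removes its last term.

\begin{lemma}\label{lem box}
(i) Let $E$ be an open set with smooth boundary, $F\subset E$ a bounded Borel
set, and $r>0$. Suppose that all balls with centers in $F$ and radii at most
$16r$ are regular. Suppose also that $|B_r(y)\setminus E|\geq2\eta|B_r(y)|$ for
all $y\in F$. Then
$$
|F|\leq N(n)\,r\,\cH^{n-1}\big(\partial E\cap\{d(\cdot,F)<5r\}\big).
$$

(ii) If all balls with centers in $B_r(x)$ and radii at most $32r$ are regular,
then \eqref{poincare} holds.
\end{lemma}

\begin{proof}
(i) For $y\in F$ the ratio $|B_s(y)\setminus E|/|B_s(y)|$ is continuous in $s$
and vanishes for small $s$. So it equals $2\eta$ for some $s=s(y)\leq r$. Apply
\eqref{r2} on $B_s(y)$ to $\min(1,k\,d(\cdot,M\setminus E))$ and let
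$k\to\infty$. The left-hand side tends to $2\eta|B_s(y)|$, because
$2\eta\leq1/2$. Thus
$$
\eta|B_s(y)|\leq N_0r\,\cH^{n-1}(\partial E\cap B_{5s}(y)).
$$
By Vitali's lemma there are disjoint balls $B_{5s_i}(y_i)$ from this family such
that the balls $B_{25s_i}(y_i)$ cover $F$. Since
$|B_{25s_i}(y_i)|\leq D^5|B_{s_i}(y_i)|$, summing over $i$ proves (i).

(ii) Let $B=B_r(x)$. We may assume that $0$ is a median of $\phi$ on $B$. For a
regular value $t>0$ of $\phi$ put $E=\{\phi>t\}$ and $F=E\cap B$. If $y\in F$,
then $B\subset B_{2r}(y)\subset B_{4r}(x)$, and so
$$
|B_{2r}(y)\setminus E|\geq|B|/2\geq2\eta|B_{2r}(y)|.
$$
Part (i), with $2r$ in place of $r$, gives
$$
|B\cap\{\phi>t\}|\leq Nr\,\cH^{n-1}(\{\phi=t\}\cap B_{11r}(x)).
$$
Integrate in $t$, use the coarea formula, and do the same for $-\phi$. This
bounds $\int_B|\phi|\,d\mu$, and \eqref{poincare} follows.
\end{proof}

\section{The Fefferman--Phong inequality and existence of correctors}
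\label{sec corr}

Throughout this section $\nu<2p+1$, a point $o$ is fixed, and we suppose the
following.

\begin{assumption}\label{ass loc}
All balls with centers in $B_{20}(o)$ and radii at most $1/2$ are regular, and
\eqref{morrey} holds with $R_0=1/32$ and some $\theta\in(0,1]$.
\end{assumption}

Put $\Omega=B_{10}(o)$ and $\bar\mu=\mu/|B_1(o)|$. Let $\|\cdot\|_q$ be the norm
in $L_q(\Omega,\bar\mu)$. The case $\Omega=M$ is allowed. Unless we say
otherwise, constants depend only on $n,p,\delta$. Note that $p>1$.

\begin{lemma}\label{lem vol}
We have $\bar\mu(B_{11}(o))\leq N$ and $\|\rho\|_p\leq N\theta$. For
$x\in\Omega$ and $r\leq1$ we have $\bar\mu(B_r(x))\geq r^\nu/N$.
\end{lemma}

\begin{proof}
If $x\in B_{20}(o)$ and $d(x,y)\leq r\leq1/2$, then
\begin{equation}\label{near}
|B_r(y)|\leq|B_{2r}(x)|\leq D|B_r(x)|.
\end{equation}
Using this repeatedly along a geodesic from $o$ to $x\in\Omega$, we find
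$|B_1(o)|\leq N|B_{1/2}(x)|$. Iteration of \eqref{r1} now gives the last
assertion.

Let $1\leq R\leq11$, and let $\{x_i\}$ be a maximal $1/4$-separated subset of
$B_{R-1/8}(o)$. The balls $B_{1/8}(x_i)$ are disjoint and lie in $B_R(o)$, and
the balls $B_1(x_i)$ cover $B_{R+1/2}(o)$. Hence
$|B_{R+1/2}(o)|\leq D^3|B_R(o)|$, which yields $\bar\mu(B_{11}(o))\leq N$.
Finally, by \eqref{near} and Fubini's theorem,
$$
\|\rho\|_p^p\leq D\int_{B_{11}(o)}
\Big(\fint_{B_{1/32}(x)}\rho^p\,d\mu\Big)\bar\mu(dx)\leq N\theta^p.
$$
\end{proof}

For $k\geq7$ and $x\in\Omega$ set
$$
r_k=2^{-k},\qquad A_ku(x)=\fint_{B_{r_k}(x)}u\,d\mu,\qquad
I=\sum_{k\geq7}r_kA_k.
$$
If $u,v\geq0$ and $v=0$ outside $\Omega$, then \eqref{near} gives
\begin{equation}\label{sym}
\int_\Omega u\,A_kv\,d\mu\leq D\int_\Omega v\,A_ku\,d\mu.
\end{equation}
In particular, $\|A_kv\|_q\leq D\|v\|_q$ for $q\geq1$.

Let $\phi\in C_0^\infty(\Omega)$ and $k\geq11$. Lemma \ref{lem box} (ii) shows
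that $|A_{k+1}\phi-A_k\phi|\leq Nr_kA_{k-4}|\nabla\phi|$ in $\Omega$. Summing,
we get in $\Omega$
\begin{equation}\label{tele}
|\phi-A_k\phi|\leq N\sum_{i\geq k-4}r_iA_i|\nabla\phi|,
\qquad|\phi|\leq NI(|\phi|+|\nabla\phi|).
\end{equation}

In $\bR^n$ the next lemma is the Fefferman--Phong inequality \cite{Fe}. We
follow Chiarenza and Frasca \cite{CF} in replacing the potential by a majorant
of Muckenhoupt class $A_1$. For the Euclidean form of this argument with bounded
radii see \cite[Section 3]{Kr}.

\begin{lemma}\label{lem FP}
For all $\phi\in H_0^1(\Omega)$,
$$
\int_\Omega\rho\phi^2\,d\bar\mu
\leq N\theta(\|\nabla\phi\|_2^2+\|\phi\|_2^2).
$$
\end{lemma}

\begin{proof}
Put $\gamma=1+\rho/\theta$ and
$$
\gamma_t(x)=\Big(\fint_{B_t(x)}\gamma^p\,d\mu\Big)^{1/p},\qquad
W(x)=\sup_{0<t\leq1/32}\gamma_t(x).
$$
The function $W$ is locally bounded, $W\geq\gamma\geq1$, and
$\gamma_t\leq2t^{-2}$ for $t\leq1/32$. We claim that, for $0<a<p$, $k\geq7$,
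and $x\in\Omega$,
\begin{equation}\label{A1}
A_k(W^a)(x)\leq N(a)\Lambda^a,\qquad\Lambda=\min(W(x),r_k^{-2}).
\end{equation}
Write $r=r_k$ and let $y\in B_r(x)$. If $1/64<t\leq1/32$, then
$\gamma_t(y)\leq N\leq N\Lambda$. If $r\leq t\leq1/64$, then
$\gamma_t(y)\leq N\gamma_{2t}(x)\leq N\Lambda$ by doubling. For the remaining
radii, Vitali's lemma and doubling give the weak type estimate
$$
\big|\{y\in B_r(x):\sup_{t<r}\gamma_t(y)>\tau\}\big|
\leq N\tau^{-p}\int_{B_{2r}(x)}\gamma^p\,d\mu
\leq N(\Lambda/\tau)^p|B_r(x)|.
$$
Since $a<p$, integration in $\tau$ proves \eqref{A1}.

Split the sum defining $I$ at $r_k=W(x)^{-1/2}$. Then \eqref{A1} yields
\begin{equation}\label{IW}
I(W^a)\leq N(a)W^{a-1/2}\quad\text{in }\Omega,\qquad1/2<a<p.
\end{equation}
Take $a=p/2$. As $p>1$, both $a$ and $a+1/2$ are admissible in \eqref{IW}. It
suffices to consider $\phi\in C_0^\infty(\Omega)$. With $h=|\phi|+|\nabla\phi|$,
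\eqref{tele} and the Cauchy--Schwarz inequality give
$$
\phi^2\leq NI(W^a)\,I(h^2W^{-a})\leq NW^{a-1/2}I(h^2W^{-a}).
$$
Hence, by \eqref{sym} and \eqref{IW},
$$
\int_\Omega W\phi^2\,d\mu\leq N\int_\Omega h^2W^{-a}I(W^{a+1/2})\,d\mu
\leq N\int_\Omega h^2\,d\mu.
$$
Since $\rho\leq\theta W$, the assertion follows.
\end{proof}

Fix $q=q(n,p,\delta)$ such that
$$
(\nu-1)/2<q<p.
$$
This choice is the only place where we need more than $p>1$. Let $P_t$ be the
Dirichlet heat semigroup of $\Omega$, and let $G_\Omega(t,x,y)$ be its kernel
with respect to $\bar\mu$.

\begin{lemma}\label{lem trace}
Let $F\geq0$ be a bounded Borel function on $\Omega$ and $\eps\in(0,1]$. For
every minimizing geodesic $\sigma$ with endpoints in $B_3(o)$,
$$
\int_\sigma\int_0^\infty e^{-\eps t}P_tF\,dt\,ds\leq N\eps^{-1}\|F\|_q.
$$
\end{lemma}

\begin{proof}
Let $\phi\in C_0^\infty(\Omega)$ and $k\geq11$. By \eqref{tele},
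$\|\phi-A_k\phi\|_2\leq Nr_k\|\nabla\phi\|_2$. By Lemma \ref{lem vol},
$$
\|A_k\phi\|_2^2\leq\|A_k\phi\|_\infty\|A_k\phi\|_1
\leq Nr_k^{-\nu}\|\phi\|_1^2.
$$
It follows that
$\|\phi\|_2\leq Nr(\|\nabla\phi\|_2+\|\phi\|_2)+Nr^{-\nu/2}\|\phi\|_1$ for all
$r>0$. Minimizing in $r$, we obtain Nash's inequality
$$
\|\phi\|_2^{2+4/\nu}\leq N(\|\nabla\phi\|_2^2+\|\phi\|_2^2)\|\phi\|_1^{4/\nu}.
$$
By Davies's method \cite[Theorem 3.25]{CKS}, this inequality implies
\begin{equation}\label{gauss}
G_\Omega(t,x,y)\leq Nt^{-\nu/2}e^{-d(x,y)^2/(Nt)},
\qquad x,y\in\Omega,\quad t\leq1,
\end{equation}
with a constant depending only on $\nu$ and the constant in Nash's inequality.
The semigroup property then gives $G_\Omega\leq N$ for $t\geq1$.

Since $\sigma$ is minimizing, its part inside any ball of radius $r$ has length
at most $2r$. Its total length is at most $6$. Thus, for all $y\in\Omega$ and
$t>0$,
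$$
\int_\sigma G_\Omega(t,\cdot,y)\,ds\leq N(1+t^{-(\nu-1)/2}).
$$
H\"older's inequality and $P_t1\leq1$ now give
$$
\int_\sigma P_tF\,ds\leq N\Big(\int_\sigma P_t(F^q)\,ds\Big)^{1/q}
\leq N(1+t^{-(\nu-1)/(2q)})\|F\|_q.
$$
The singularity at $t=0$ is integrable by the choice of $q$.
\end{proof}

\begin{theorem}\label{thm corr}
For each $\eps\in(0,1]$ there is $\bar\theta=\bar\theta(n,p,\delta,\eps)\in(0,1]$
such that, if Assumption \ref{ass loc} holds with $\theta\leq\bar\theta$, then
$B_1(o)$ has an $\eps$-corrector.
\end{theorem}

\begin{proof}
Here constants may also depend on $\eps$. Take $\lambda$ from Definition
\ref{def corr} and a smooth function $V$ on $M$ with
$\rho\leq V\leq\rho+\theta$. Put
$\cE(\phi)=\|\nabla\phi\|_2^2+\eps\|\phi\|_2^2$. By Lemmas \ref{lem vol} and
\ref{lem FP},
\begin{equation}\label{form}
\|V\|_1+\|V\|_p\leq N\theta,\qquad
\lambda\int_\Omega V\phi^2\,d\bar\mu\leq N_1\theta\,\cE(\phi),
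\quad\phi\in H_0^1(\Omega).
\end{equation}
Fix $\ell_0\geq2$ with $1/\ell_0\leq1/q-1/p$, and assume that
$N_1\theta\leq1/(2\ell_0)$. By the Lax--Milgram theorem there is
$w\in H_0^1(\Omega)$ solving
\begin{equation}\label{eq w}
\eps w-\Delta w=\lambda V(1+w)=:F.
\end{equation}
Testing with the negative part of $w$ and using \eqref{form}, we see that
$w\geq0$. Since $V$ is smooth and $\Omega$ is relatively compact, standard
elliptic theory shows that $w$ is bounded and is smooth in $\Omega$. The size
of $\sup w$ will not be used.

For $2\leq\ell\leq\ell_0$, test \eqref{eq w} with $w^{\ell-1}$. We have
$4(\ell-1)/\ell^2\geq2/\ell$ and $w^{\ell-1}\leq1+w^\ell$. So
$$
\frac2\ell\,\cE(w^{\ell/2})\leq\lambda\|V\|_1
+2\lambda\int_\Omega Vw^\ell\,d\bar\mu
\leq N\theta+\frac1\ell\,\cE(w^{\ell/2}).
$$
Taking $\ell=2$ and $\ell=\ell_0$, we obtain
\begin{equation}\label{est w}
\|\nabla w\|_2^2+\|w\|_2^2+\|w\|_{\ell_0}^{\ell_0}\leq N\theta.
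\end{equation}
In particular, $\|F\|_q\leq N\|V\|_p(1+\|w\|_{\ell_0})\leq N\theta$. By
\eqref{eq w}, $w=\int_0^\infty e^{-\eps t}P_tF\,dt$. This holds at every point
of $\Omega$, because both sides are continuous. Lemma \ref{lem trace} therefore
gives
\begin{equation}\label{tr w}
\int_\sigma w\,ds\leq N\theta
\end{equation}
for all geodesics $\sigma$ in Definition \ref{def corr}.

Set $f=\lambda^{-1}\log(1+w)$. Then $f\geq0$ and
$$
\Delta f+\lambda|\nabla f|^2=\frac{\Delta w}{\lambda(1+w)}
=\frac{\eps w}{\lambda(1+w)}-V\leq\eps-\rho,
$$
which is \eqref{c1}. Since $\lambda\geq2$, we have $e^f-1\leq e^{2f}-1\leq w$
and $|\nabla f|\leq|\nabla w|$. For small $\theta$, conditions \eqref{c2} and
\eqref{c3} thus follow from \eqref{est w} and \eqref{tr w}.
\end{proof}

\section{Proof of Theorems \ref{thm main} and \ref{thm approx} and their
corollaries}\label{sec proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
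Decreasing $\delta$ strengthens the assertions, so we may assume that
$n+\delta<2p+1$. Take $\eps_0$ from Lemma \ref{lem reg} and let
$\theta=\bar\theta(n,p,\delta,\eps_0)$. We claim that all balls of radius at
most $32R_0$ are regular.

Suppose that $B_{s_1}(x_1)$ is not regular and $s_1\leq32R_0$. By Lemma
\ref{lem reg} it has no $\eps_0$-corrector. By Theorem \ref{thm corr},
Assumption \ref{ass loc} then fails for the metric $s_1^{-2}g$ and $o=x_1$.
This metric does satisfy \eqref{morrey} for radii up to $1/32$, since
\eqref{morrey} is scale invariant. Hence there is a ball $B_{s_2}(x_2)$ that is
not regular and satisfies
$$
s_2\leq s_1/2,\qquad d(x_1,x_2)<20s_1.
$$
Repeating the argument, we get balls $B_{s_i}(x_i)$, none of them regular, with
$s_i\to0$ and $x_i\in B_{40s_1}(x_1)$. By completeness, $\rho$ is bounded on
$B_{50s_1}(x_1)$. So, for large $i$, we have $s_i^2\rho\leq\eps_0$ on
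$B_{10s_i}(x_i)$. Then $f=0$ is an $\eps_0$-corrector for $B_{s_i}(x_i)$. This
contradicts Lemma \ref{lem reg} and proves the claim.

To get \eqref{BG}, write $R=2^ktr$ with an integer $k\geq0$ and $1\leq t<2$, and
iterate \eqref{r1}. Inequality \eqref{poincare} follows from Lemma
\ref{lem box} (ii). The claim also shows that Assumption \ref{ass loc} holds
for $r^{-2}g$ at every point whenever $r\leq R_0$. Theorem \ref{thm corr} and
Lemma \ref{lem reg} then give \eqref{bishop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm approx}]
Fix $\delta=\delta(n,p)\in(0,1]$ with $n+\delta<2p+1$. Let $\theta$ be the
smaller of $\bar\theta(n,p,\delta,\eps_0)$ and $\bar\theta(n,p,\delta,\eps)$.
As we have just seen, Assumption \ref{ass loc} holds for $r^{-2}g$. So $B_r(o)$
has an $\eps$-corrector. The assertions follow by rescaling Lemma
\ref{lem change} and \eqref{c2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
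By \eqref{BG}, the doubling inequality holds up to scale $R_0$ with a constant
$N(n)$. The covering argument in Lemma \ref{lem vol} then bounds, in terms of
$n,r,R,R_0$, the number of disjoint $r$-balls in an $R$-ball. Gromov's
criterion gives (i).

On a geodesic space, doubling and \eqref{poincare} imply the $L_2$ Poincar\'e
inequality with the same ball on both sides \cite[Sections 5 and 9]{HK}. By the
theorem of Grigor'yan \cite{Gr} and Saloff-Coste (see \cite[Chapter 5]{SC}),
doubling and this inequality up to a given scale imply the parabolic Harnack
inequality and two-sided Gaussian bounds up to that scale. The resulting
constants depend only on the doubling and Poincar\'e constants. This proves
(ii).

For (iii), rescale so that the diameter is $1$. Then Assumption \ref{ass loc}
holds, $\Omega=M$, and $\bar\mu$ is a probability measure. Suppose that there
are harmonic $1$-forms $\alpha_1,\dots,\alpha_{n+1}$ that are orthonormal in
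$L_2(\bar\mu)$. Bochner's formula and Lemma \ref{lem FP}, applied to
$|\alpha_i|$, give
$$
\|\nabla\alpha_i\|_2^2\leq\int_M\rho|\alpha_i|^2\,d\bar\mu
\leq N\theta(\|\nabla\alpha_i\|_2^2+1).
$$
So $\|\nabla\alpha_i\|_2^2\leq N\theta$ for small $\theta$. By \eqref{poincare},
$$
\|\langle\alpha_i,\alpha_j\rangle-\delta_{ij}\|_1
\leq N\|\nabla\langle\alpha_i,\alpha_j\rangle\|_1\leq N\theta^{1/2}.
$$
If $\theta$ is small, the Gram matrix of these $n+1$ forms is therefore
invertible at some point. That is impossible in dimension $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor weak}]
Use Remark \ref{rem} (ii) with $p=n/2-1/4$. For small $\theta_1$, Corollary
\ref{cor} applies and all balls are regular. If $r=(2|E|/v)^{1/n}$, then at
least half of any ball of radius $r$ lies outside $E$. Lemma \ref{lem box} (i)
with $F=E$ gives the isoperimetric inequality.
\end{proof}

\section{Two examples}\label{sec ex}

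In both examples $K\geq2$ is fixed and a parameter $L$ tends to infinity.
Constants written as $N$ may depend on $n$ and $K$, but not on $L$. Each metric
satisfies $K^{-2}g_0\leq g\leq g_0$, where $g_0$ is the Euclidean metric of
$\bR^n$. Thus $g$ is complete, and $B_r(x)$ lies between the Euclidean balls of
radii $r$ and $Kr$ about $x$.

\begin{example}\label{ex 1}
We prove Theorem \ref{thm sharp} by shortening a line. Metrics of this kind were
used for scalar curvature by Lee, Naber, and Neumayer \cite{LNN} and, in
dimension three, by Kazaras and Xu \cite{KX}. By Remark \ref{rem} (i) we may
take $p=(n-1)/2$.

Fix a smooth nondecreasing function $\Phi$ equal to $-\log K$ on $(-\infty,-2]$
and to $0$ on $[-1,\infty)$. Let $L\geq1+\sup\Phi'$. For
$(y,z)\in\bR^{n-1}\times\bR$ put $s=|y|$ and
$$
g=ds^2+h(s)^2d\omega^2+a(s)^2dz^2,\qquad a(s)=\exp\Phi(L^{-1}\log s),
$$
where $d\omega^2$ is the round metric of $S^{n-2}$. We take $h=s$ if $n\geq4$,
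and $h=s/(Ka)$ if $n=3$. Near the axis $h=s$ and $a=1/K$, so $g$ is smooth. It
is flat outside the region $e^{-2L}\leq s\leq e^{-L}$.

If $n\geq4$, the eigenvalues of the curvature operator are $0$, $-a''/a$, and
$-a'/(sa)$. Hence $\rho\leq NL^{-1}s^{-2}$ and
$\int_{\bR^{n-1}}\rho^p\,dy\leq NL^{1-p}$.

If $n=3$, then $(ha)''=0$, and the eigenvalues of $\Ric$ are
$$
-\frac{(ha')'}{ha}=-\frac{\Phi''}{L^2s^2},\qquad
-\frac{(ah')'}{ha}=\frac{\Phi''}{L^2s^2},\qquad
\frac{2h'a'}{ha}=\frac{2\Phi'}{Ls^2}\Big(1-\frac{\Phi'}L\Big)\geq0.
$$
Hence $\rho\leq NL^{-2}s^{-2}$ and $\int_{\bR^2}\rho\,dy\leq NL^{-1}$.

In both cases $\int_{\bR^{n-1}}\rho^p\,dy\leq NL^{-1/2}$. So, for every ball,
$$
\fint_{B_r(x)}\rho^p\,d\mu\leq NL^{-1/2}r^{1-n}=NL^{-1/2}r^{-2p}.
$$
For large $L$ this is Assumption \ref{ass} $(p,\theta)$ with $R_0=\infty$.

Set $c=1$ if $n\geq4$ and $c=1/K$ if $n=3$. Then $d\mu\leq c\,dy\,dz$, with
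equality for $s\geq1/2$. Take $x=(y_0,0)$ with $|y_0|=1$ and put
$S=\{1/2<|y|<3/2\}$. Traveling along the axis, where $a=1/K$, we see that
$$
S\times(-K,K)\subset B_4(x),\qquad\text{whereas}\qquad
B_{1/2}(x)\subset S\times(-1/2,1/2).
$$
Hence $|B_4(x)|\geq2K|B_{1/2}(x)|$. The points $(y_0,k)$ with integer $|k|<K$
lie in $B_4(x)$, and the balls of radius $1/2$ about them are disjoint.

Finally, let $\phi=z$. Then $|\nabla\phi|\leq K$, and $|\nabla\phi|=1$ for
$s\geq e^{-L}$. Also $B_{44}(x)\subset\{s<45,\ |z|<44K\}$. For large $L$ we
obtain
$$
\int_{B_{44}(x)}|\nabla\phi|\,d\mu\leq N(n)cK,\qquad
\int_{B_4(x)}|\phi-\phi_{B_4(x)}|\,d\mu\geq cK^2/N(n).
$$
This completes the proof of Theorem \ref{thm sharp}.
\end{example}

\begin{example}\label{ex 2}
Fix a smooth function $\Psi$ with values in $[-\log K,0]$ that equals $-\log K$
on $[-3,-2]$ and vanishes outside $(-4,-1)$. In polar coordinates on $\bR^n$ let
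$$
g=ds^2+h(s)^2d\omega^2,\qquad h(s)=s\exp\Psi(L^{-1}\log s).
$$
We have $|h'|\leq1+N/L$ and $|h''|\leq N/(Ls)$. So the sectional curvatures
$-h''/h$ and $(1-h'^2)/h^2$ are at least $-NL^{-1}s^{-2}$. They vanish unless
$e^{-4L}<s<e^{-L}$. Therefore $\int\rho^{n/2}\,d\mu\leq NL^{1-n/2}$. For any
$\theta>0$, Assumption \ref{ass} $(n/2,\theta)$ thus holds with $R_0=\infty$
once $L$ is large.

On the other hand, with $r=e^{-2L}$ and $L\to\infty$,
$$
r^{-n}|B_r(0)|\to K^{1-n}\omega_n,\qquad|B_1(0)|\to\omega_n.
$$
Since $K$ is arbitrary, for $p\leq n/2$ no choice of $\theta$ yields an estimate
$|B_R(x)|\leq C(R/r)^n|B_r(x)|$ with $C$ independent of the manifold.
\end{example}

\end{document}
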